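\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\DeclareMathOperator*{\esssup}{esssup}
\DeclareMathOperator*{\essinf}{essinf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\eps}{\varepsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\bJ}{\mathbb J}
\newcommand{\bS}{\mathbb S}
\newcommand{\bB}{\mathbb B}
\newcommand{\bW}{\mathbf W}
\newcommand{\sF}{\mathscr F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
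\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\dt}{\mathfrak d_t}
\newcommand{\dw}{\mathfrak d_\omega}

\begin{document}

\title{Existence and Uniqueness of Viscosity Solutions for\\
Fully Nonlinear Backward SPDEs without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove comparison, existence and uniqueness for viscosity solutions of fully
nonlinear, degenerate parabolic backward stochastic partial differential
equations. The Hamiltonian is only predictable in $(\omega,t)$, may depend on
the solution and on its martingale integrand, and need not be convex or come
from a control problem. The main hypothesis is the Crandall--Ishii--Lions
structure condition, imposed separately at almost every $(\omega,t)$.
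This extends the theorem of Qiu [arXiv:2610.10806] from Bellman equations to
general equations, among them stochastic Isaacs equations with random,
degenerate and controlled diffusion. The growth constants of the coefficients
may also be random and unbounded. Bounded solutions are unique with no moment
condition on these constants. Solutions of polynomial growth are unique when the
time integral of the growth constant has all exponential moments, and no single
exponential moment suffices. The comparison proof replaces a random subsolution
by a deterministic semicontinuous envelope in finitely many variables.
\end{abstract}

\section{Introduction}

When the coefficients of a control problem are random, dynamic programming
leads to a backward stochastic partial differential equation (BSPDE). Peng
derived this equation in \cite{Peng92} and asked in \cite{Peng99,Peng10} for a
well-posedness theory in the fully nonlinear case. Qiu \cite{Qiu26} has
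recently given one for Bellman Hamiltonians with deterministic growth and
Lipschitz constants. The present paper treats general Hamiltonians and random
constants.

Let $W$ be an $m$-dimensional Wiener process on a complete probability space
$(\Omega,\sF,\bP)$, with augmented filtration $(\sF_t)$. We consider
\begin{equation}\label{BSPDE}
\left\{\begin{aligned}
-du&=H(t,x,u,Du,D^2u,\psi,D\psi)\,dt-\psi\,dW_t,
   &&(t,x)\in[0,T)\times\bR^d,\\
u(T,x)&=G(x),&&x\in\bR^d.
\end{aligned}\right.
\end{equation}
Both $u$ and $\psi$ are unknown, and $H,G$ depend measurably on $\omega$. The
main example is the Hamiltonian of a zero-sum game with recursive payoff,
\begin{equation}\label{Isaacs}
H^-(t,x,r,p,A,z,B)=\sup_{\theta^1}\inf_{\theta^2}
\Big\{\tr\big(\tfrac12\sigma\sigma'A+\sigma B\big)+\beta\cdot p
+f(t,x,r,z+\sigma'p,\theta)\Big\},
\end{equation}
where $\theta=(\theta^1,\theta^2)$ and $\beta,\sigma$ are evaluated at
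$(t,x,\theta)$. Exchanging the supremum and the infimum gives $H^+$. The equation
of \cite{Qiu26} is the case of one player with $f$ independent of $(r,z)$.

Viscosity solutions with random test fields were introduced in \cite{Qiu18}.
Qiu and Zhang \cite{QZ23} extended the notion to \eqref{Isaacs}. Their
uniqueness results require a deterministic diffusion coefficient with further
structure, and the uniqueness theorem of \cite{LM26} for jump diffusions also
takes this coefficient deterministic. For Isaacs equations with Neumann
conditions, Buckdahn, Li and Li \cite{BLL26} prove uniqueness in a
one-dimensional linear setting. Random, degenerate and controlled diffusions
are allowed in \cite{Qiu26}, whose proof uses the Bellman structure twice. Its
upper comparison fields follow a single control, and its lower fields are
mollified subsolutions, which remain subsolutions by concavity of the
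Hamiltonian. Neither construction is available for \eqref{Isaacs}. The
comparison theorems for nonconvex path-dependent equations in
\cite{EZ16,RTZ17,TZ24} require continuity in the Brownian path.

We keep the definition of viscosity solution from \cite{Qiu26}.
Theorem~\ref{thm-local} is a comparison principle on bounded domains. If $H$
does not depend on the undifferentiated $\psi$, its hypotheses are the
analogues of those in the deterministic theorem \cite[Theorem~8.2]{CIL}, imposed
at almost every $(\omega,t)$ with bounds that are pathwise square integrable
in time. Under a Lipschitz condition with a random constant $K_t$,
Theorems~\ref{thm-exist} and~\ref{thm-unique} give existence and uniqueness for
\eqref{BSPDE}. The uniqueness class always contains the bounded fields. It
contains the polynomial class of \cite{Qiu26} if $\int_0^TK_t\,dt$ has all
exponential moments, and Proposition~\ref{prop-sharp} shows that an exponential
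moment of fixed order is not enough. Theorem~\ref{thm-game} identifies the
solutions for $H^\pm$ with the values of the game. Throughout, solutions are
continuous, $H$ is finite, and its Lipschitz constant in $\psi$ is
deterministic.

The comparison proof approximates $H$ by a function of finitely many Wiener
integrals $\bW_t$ and absorbs the error into a scalar backward equation. The
least deterministic upper semicontinuous function of $(t,x,\bW_t)$ that dominates
the corrected subsolution is then a subsolution in the sense of Crandall and
Lions, and we double variables for these envelopes. The matrix inequality in
the theorem on sums controls the entry corresponding to $D\psi$, and a small
change of unknown controls the entry corresponding to $\psi$. Both bounds are
independent of the number of Wiener integrals. For this reason no regularity
in $\omega$ is needed.

Several ingredients come from earlier work. Contact points are found by
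optimal stopping as in \cite{EKTZ14,Qiu18,Qiu26}. Scalar correctors and
Markovian approximations of the data are used in \cite{Qiu18,QZ23}, and
sublinear expectations in \cite{EKTZ14,QZ23}. Ren, Touzi and Zhang
\cite{RTZ17} reduce path-dependent subsolutions to finite-dimensional ones by a
sup-convolution in the path. Our envelope and Perron arguments use the
local modification of Bayraktar and S\^{\i}rbu \cite{BS12}. Gaining a quadratic
gradient term by a change of unknown is classical; see \cite{Kob00}.

Section~2 fixes the assumptions. Section~3 defines viscosity solutions and
proves a continuous dependence estimate, from which Section~4 derives existence
and Section~5 uniqueness. Section~6 treats games. The appendix proves that
classical subsolutions are viscosity subsolutions.

\section{Preliminaries}

We write $E_t$ for conditional expectation given $\sF_t$, $\bB_R(x)$ for open
balls, $\bB_R=\bB_R(0)$, and $\varpi(x)=(1+|x|^2)^{1/2}$. Symmetric matrices carry
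the operator norm and other matrices the Frobenius norm. Let $\cL^2$ be the
space of predictable processes that are square integrable for $d\bP\otimes dt$,
and let $L^{1+}=\bigcup_{\lambda>1}L^\lambda(\sF_T)$. A predictable process
$\Lambda$ is \emph{pathwise square integrable} if $\int_0^T\Lambda_t^2dt<\infty$
a.s. A \emph{field} is an adapted random function that is a.s.\ jointly
continuous in $(t,x)$. Statements about Hamiltonians and residuals hold outside
a $d\bP\otimes dt$-null set that does not depend on the other variables.

The arguments of $H$ are collected in
\[
J=(x,r,p,A,z,B)\in\bR^d\times\bR\times\bR^d\times\bS^d\times\bR^m
\times\bR^{m\times d}.
\]
Put $S(J)=|z|^2+|B|^2$ and $H^0(t,x)=H(t,x,0,\dots,0)$. For $q=(p,z)$ and
$X\in\bS^{d+m}$ with blocks $X_{11}\in\bS^d$, $X_{21}\in\bR^{m\times d}$,
$X_{22}\in\bS^m$, define
\[
\bF(t,x,r,q,X)=H(t,x,r,p,X_{11},z,X_{21})+\tfrac12\tr X_{22}.
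\]
Let $X[a,\zeta]$ be the quadratic form of $X$ at $(a,\zeta)\in\bR^d\times\bR^m$.
For $\alpha>0$, let $\cM_\alpha$ be the set of pairs $(X,Y)$ with
\[
|X_{11}|,|Y_{11}|\le3\alpha,\qquad
X[a,\zeta]-Y[\bar a,\zeta]\le3\alpha|a-\bar a|^2
\quad\text{for all }a,\bar a,\zeta .
\]

\noindent$(\cA1)$
(i) $H$ is predictable in $(\omega,t)$ and continuous in $J$, and $\bF$ is
nondecreasing in $X$. For a constant $L$, the function $H-Lr$ is nonincreasing
in $r$ and $H$ is $L$-Lipschitz in $z$.

(ii) For each $R$ there are a pathwise square integrable $\Lambda_R\ge1$ and a
predictable $\mu_R(t,\cdot):[0,\infty)\to[0,\infty)$, nondecreasing, with
$\mu_R(t,0+)=0$ and $\mu_R(t,1)\le\Lambda_R(t)$, such that the following holds.
If $|x|,|y|,|r|\le R$, then $|H(t,x,r,0,0,0,0)|\le\Lambda_R(t)$ and
\begin{equation}\label{structure}
\bF(t,x,r,q,X)-\bF(t,y,r,q,Y)
\le\mu_R\big(t,\alpha|x-y|^2+|x-y|\big)+\Lambda_R(t)^{1/2}|x-y||z|
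\end{equation}
for all $\alpha>0$, $(X,Y)\in\cM_\alpha$ and $q=(\alpha(x-y),z)$.

\medskip
We combine $(\cA1)$ with one of the next two conditions.

\medskip\noindent$(\cA2)$
For a pathwise square integrable $K\ge0$, whenever $x=\bar x$ and $z=\bar z$,
\[
|H(t,J)-H(t,\bar J)|\le K_t\big(|r-\bar r|+\varpi(x)|p-\bar p|
+\varpi(x)^2|A-\bar A|\big)+K_t^{1/2}\varpi(x)|B-\bar B|.
\]

\noindent$(\cA2')$
Inequality \eqref{structure} holds without its last term. Moreover,
$|H(t,J)-H(t,\bar J)|\le\mu_R(t,|J-\bar J|)$ whenever $z=\bar z$ and all other
components have norm at most $R$.

\medskip
If $H$ is independent of $z$, then $(\cA2')$ only asks that
$\sup_{|J|\le R}|H(t,J)|$ be pathwise square integrable for each $R$.

\begin{rmk}\label{rmk-isaacs}
For \eqref{Isaacs}, the second-order part of $\bF$ inside the braces is
$\frac12\sum_kX[\sigma^k,e_k]$, where $\sigma^k$ are the columns of $\sigma$ and
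$(e_k)$ is the basis of $\bR^m$. It is nondecreasing in $X$, and it contributes
at most $\frac32\alpha|\sigma(t,x,\theta)-\sigma(t,y,\theta)|^2$ to the left side
of \eqref{structure}. Hence $(\cA1)$ and $(\cA2)$ hold if, uniformly in
$\theta$, the coefficients $\beta,\sigma$ are locally Lipschitz in $x$ with
linear growth, $f$ is Lipschitz in $(r,z)$, $f$ is locally uniformly continuous
in $x$ uniformly in $z$, and $f(t,x,0,0,\theta)$ is locally bounded. The
constants for $\beta$ and the squares of those for $\sigma$ may be any pathwise
square integrable processes. In particular, the assumptions of \cite{Qiu26}
imply $(\cA1)$ and $(\cA2)$ with a constant $K$.
\end{rmk}

Under $(\cA2)$ we measure growth by the weights
\[
P_\nu(t,x)=\exp\Big(-\nu(\nu+2)\int_0^tK_s\,ds\Big)\varpi(x)^\nu,\qquad\nu>0.
\]
Let $\cU$ be the class of fields $u$ such that, for some $\nu>0$,
\[
\sup_{t,x}\big(|u|-\eps P_\nu\big)^+\in L^{1+}\qquad\text{for every }\eps>0.
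\]
It contains all bounded fields. For existence we impose the same growth on the
data.

\medskip\noindent$(\cA3)$
$G$ is $\sF_T$-measurable and continuous in $x$. For some $\nu>0$ and every
$\eps>0$,
\[
\zeta_\eps:=\sup_x\big(|G|-\eps P_\nu(T,\cdot)\big)^+
+\int_0^T\sup_x\big(|H^0|-\eps P_\nu\big)^+dt\in L^{1+}.
\]

Replacing $u$ by $e^{Lt}u$, $H$ by $e^{Lt}H(t,x,e^{-Lt}(r,p,A,z,B))-Lr$ and $K$
by $K+L$ preserves the assumptions, the class $\cU$ and the notion of solution
below. \emph{In Section~3 and in all proofs we therefore take $H$ nonincreasing
in $r$.} Statements for supersolutions follow from those for subsolutions by
passing to $-u$ and $-H(t,x,-(r,p,A,z,B))$.

For $\zeta\in L^2(\sF_T)$, let $\cE_t[\zeta]$ be the essential supremum of the
conditional expectations of $\zeta$ under the Girsanov measures that give $W$ a
drift bounded by $L$. By \cite{EPQ97}, this supremum is attained and, for
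$a\in\cL^2$,
\begin{equation}\label{corrector}
\eta_t=\cE_t\Big[\zeta+\int_t^Ta_s\,ds\Big]\quad\text{solves}\quad
-d\eta=(a+L|Z|)\,dt-Z\,dW,\qquad Z\in\cL^2.
\end{equation}
When $\zeta,a\ge0$, we call $\eta$ the \emph{corrector} with terminal value
$\zeta$ and rate $a$. Since $\eta_t\ge E_t\zeta$, an $\sF_t$-measurable variable
bounded by $\zeta$ is bounded by $\eta_t$; the same holds at stopping times.
The inequalities of H\"older and Doob give, for every $\lambda>1$,
\begin{equation}\label{Ebound}
|\cE_t[\zeta]|\le C_\lambda\big(E_t|\zeta|^\lambda\big)^{1/\lambda},\qquad
\big\|\sup_t|\cE_t[\zeta]|\big\|_{L^\lambda}\le C_\lambda\|\zeta\|_{L^\lambda}.
\end{equation}

Next we approximate random data by functions of
\[
\bW_t=\int_0^th(s)\,dW_s,\qquad h\in C^1([0,T];\bR^{N\times m}).
\]
A function of $w\in\bR^N$ is called periodic if it is $2\pi$-periodic in each
coordinate. Finitely many choices of $h$ can always be stacked into one.

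\begin{lem}\label{lem-approx}
Let $\delta>0$.
\begin{enumerate}
\item[(i)] If $\cO$ is bounded and $u$ is a field on $[0,T]\times\overline\cO$
with $|u|\le M$, there are $h$ and a continuous $g(t,x,w)$, periodic in $w$, with
$|g|\le M$ and $\|\sup_{t,x}|u(t,x)-g(t,x,\bW_t)|\|_{L^2}<\delta$.
\item[(ii)] If $E_1,\dots,E_n$ is a predictable partition of $\Omega\times[0,T]$,
there are $h$ and continuous $\pi_i(t,w)\ge0$, periodic and Lipschitz in $w$, with
$\sum_i\pi_i=1$ and $\|1_{E_i}-\pi_i(\cdot,\bW)\|_{\cL^2}<\delta$. The same holds
for $\sF_T$-partitions of $\Omega$, with $\pi_i(T,\bW_T)$ and the norm of $L^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The variables $\exp(i\int_0^Th\,dW)$, with $N=1$, are total in $L^2(\sF_T)$.
Their conditional expectations are
$\exp(i\int_0^th\,dW-\frac12\int_t^T|h|^2ds)$. By Doob's inequality, every square
integrable martingale can therefore be approximated as in (i). Take a fine
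continuous partition of unity $(\chi_j)$ on $[0,T]\times\overline\cO$, and let
$(t_j,x_j)$ be a point of $\operatorname{supp}\chi_j$ with least time
coordinate. By dominated convergence, $u$ is close in the norm of (i) to
$\sum_j\chi_j(t,x)u(t_j,x_j)=\sum_j\chi_j(t,x)E_tu(t_j,x_j)$. Approximating these
martingales and truncating at $\pm M$ proves (i), with $g$ Lipschitz in $w$.
For (ii), apply (i) to $k\int_{(t-1/k)^+}^t1_{E_i}ds$ with $k$ large, or to
$E_t1_{E_i}$, and project the resulting vector onto the simplex.
\end{proof}

Consequently, a predictable process or an $\sF_T$-measurable variable with
values in a set of continuous functions on a locally compact separable metric
space is an a.e.\ locally uniform limit of combinations
$\sum_i\pi_i(t,\bW_t)c_i$ with $c_i$ in that set.

We use two results from \cite{CIL}. The first is the theorem on sums
\cite[Theorem~3.2 and (3.10)]{CIL}, after a linear change of variables. Let $U$
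and $-V$ be upper semicontinuous on a locally compact subset of $\bR^k$, and let
$\mathsf A$ be a positive diagonal matrix. At a local maximum of
$U(y)-V(\bar y)-\frac12\mathsf A(y-\bar y)\cdot(y-\bar y)$ there are
$\mathbf X,\mathbf Y\in\bS^k$ such that $(\mathsf A(y-\bar y),\mathbf X)$ and
$(\mathsf A(y-\bar y),\mathbf Y)$ lie in the closed superjet of $U$ at $y$ and the
closed subjet of $V$ at $\bar y$, and
\begin{equation}\label{sums}
-3\begin{pmatrix}\mathsf A&0\\0&\mathsf A\end{pmatrix}\le
\begin{pmatrix}\mathbf X&0\\0&-\mathbf Y\end{pmatrix}\le
3\begin{pmatrix}\mathsf A&-\mathsf A\\-\mathsf A&\mathsf A\end{pmatrix}.
\end{equation}
The second is \cite[Theorem~8.2]{CIL}. Let $\Phi$ be continuous, nonincreasing in
$r$ and nondecreasing in the matrix. Suppose that, for some modulus $\mu$,
\begin{equation}\label{CILcond}
\Phi(t,y,r,\alpha(y-\bar y),\mathbf X)-\Phi(t,\bar y,r,\alpha(y-\bar y),\mathbf Y)
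\le\mu\big(\alpha|y-\bar y|^2+|y-\bar y|\big)
\end{equation}
whenever \eqref{sums} holds with $\mathsf A=\alpha I$. Then comparison holds
between semicontinuous sub- and supersolutions of $-\partial_tU-\Phi=0$ in a
bounded cylinder, with zero lateral data and continuous terminal data.

\section{Viscosity solutions and a continuous dependence estimate}

\subsection{Definition of viscosity solutions}

As in \cite{Qiu26}, a \emph{test field} is a field $\phi$ on $[0,T]\times\bR^d$
with a decomposition $d\phi=\dt\phi\,dt+\dw\phi\,dW$, where $\dt\phi,\dw\phi$ are
predictable and, with norms taken on any ball,
\[
E\sup_t\|\phi\|_C^2+E\int_0^T\big(\|\phi\|_{C^2}^2+\|\dt\phi\|_C^2
+\|\dw\phi\|_{C^1}^2\big)dt<\infty.
\]
Its residual is
$\cR_\phi=-\dt\phi-H(t,x,\phi,D\phi,D^2\phi,\dw\phi,D\dw\phi)$. We write
$\cR^H_\phi$ when several Hamiltonians occur.

\begin{defn}\label{def-visc}
Let $\cO\subset\bR^d$ be open and let $u$ be a field on
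$[0,T]\times\overline\cO$. A \emph{strict upper contact} for $u$ consists of a
test field $\phi$, stopping times $\tau\le\rho\le T$, an event
$\Omega'\in\sF_\tau$ of positive probability, an $\sF_\tau$-measurable $\xi$ and
constants $\delta,\eps>0$, such that a.s.\ on $\Omega'$ we have $\tau<\rho$,
$\bB_\delta(\xi)\subset\cO$, $\phi(\tau,\xi)=u(\tau,\xi)$, and
\[
\phi\ge u,\quad\cR_\phi\ge\eps\qquad\text{on }(\tau,\rho)\times\bB_\delta(\xi).
\]
The field $u$ is a viscosity \emph{subsolution} in $\cO$ if it has no strict upper
contact. \emph{Supersolutions} are defined with $\phi\le u$ and
$\cR_\phi\le-\eps$. A viscosity \emph{solution} of \eqref{BSPDE} is a sub- and
supersolution in $\bR^d$ with $u(T,\cdot)=G$.
\end{defn}

This is the exclusion form of \cite[Definition~4.2]{Qiu26}, with the terminal and
integrability conditions on $u$ stated separately. There the contact horizon
must also exceed $\tau$ off $\Omega'$. One arranges this by restricting to
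$\{\tau\le T_0\}$ with $T_0<T$, using $\tau\wedge T_0$, and setting $\rho=T$ off
$\Omega'$.

A corrector $\eta$ with rate $a$ is a test field, and $(\cA1)$(i) gives
\begin{equation}\label{shift}
\cR_{\phi+\eta}\ge\cR_\phi+a.
\end{equation}
Let $\varphi(t,x,w)$ be smooth with compact support, $\nabla=(D_x,D_w)$ and
$\Sigma_t=\diag(I_d,h(t))$. By It\^o's formula, $\varphi(t,x,\bW_t)$ is a test
field with residual
\begin{equation}\label{lift}
-\partial_t\varphi
-\bF\big(t,x,\varphi,\Sigma_t'\nabla\varphi,\Sigma_t'\nabla^2\varphi\,\Sigma_t\big).
\end{equation}
For a deterministic $\cH(t,w,J)$, we form $\cF$ from $\cH$ as $\bF$ was formed from
$H$. The \emph{lifted operator} of $\cH$ is \eqref{lift} with $\cF(t,w,\cdot)$ in
place of $\bF(t,\cdot)$.

\subsection{Some properties of viscosity solutions}

A sequence of stopping times $\rho_k\le T$ is \emph{exhausting} if a.s.\
$\rho_k=T$ for all large $k$.

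\begin{lem}\label{lem-stop}
Let $(\rho_k)$ be exhausting. Then $u$ is a subsolution for $H$ if and only if
$u(\cdot\wedge\rho_k,\cdot)$ is a subsolution for $1_{[0,\rho_k]}H$ for every $k$.
\end{lem}

\begin{proof}
On $\{\tau<\rho_k\}$ the two fields have the same strict upper contacts, after
shortening $\rho$. On $\{\tau\ge\rho_k\}$, a strict upper contact for the stopped
field would give $\phi(\rho,\xi)\ge\phi(\tau,\xi)$ and
$\dt\phi(\cdot,\xi)\le-\eps$ on $(\tau,\rho)$. Restricting to bounded $\xi$ and
taking expectations excludes this.
\end{proof}

We call a problem \emph{localized} if $K$ and all $\Lambda_R$ belong to $\cL^2$ and
the fields considered are bounded on bounded sets of $x$. This can always be
achieved along an exhausting sequence. Indeed, it requires bounding countably
many continuous increasing adapted processes. Stop the $j$th at a level that it
reaches with probability at most $2^{-j-k}$, and let $\rho_k$ be the infimum over
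$j$. After $\rho_k$ we take $K=0$, $\mu_R=0$ and $\Lambda_R=1$.

In a localized problem $P_\nu$ is a test field. Since
$\varpi|DP_\nu|+\varpi^2|D^2P_\nu|\le\nu(\nu+2)P_\nu$, condition $(\cA2)$ gives
\begin{equation}\label{barrier}
\cR_{\phi+\eps P_\nu}\ge\cR_\phi,\qquad
\cR_{\eps(1+T-t)P_\nu}\ge\eps P_\nu-H^0.
\end{equation}
By Lemma~\ref{lem-stop}, $u-\eps P_\nu$ is thus a subsolution whenever $u$ is,
whether or not the problem is localized.

For $\tau\le\rho$ and a bounded open $O$, put
$\partial_p=([\tau,\rho]\times\partial O)\cup(\{\rho\}\times\overline O)$.

\begin{lem}[Comparison with test fields]\label{lem-LC}
Let $(\cA1)$\textup{(i)} hold and let $u$ be bounded on bounded sets. If $u$ is a
subsolution in $\cO$, then
\begin{equation}\label{LC}
\max_{\overline O}(u-\phi)(\tau,\cdot)\le
\cE_\tau\Big[\sup_{\partial_p}(u-\phi)^++\int_\tau^Ta_s\,ds\Big]
\end{equation}
for all bounded open $O\subset\cO$, stopping times $\tau\le\rho$, test fields $\phi$
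and $0\le a\in\cL^2$ with $\cR_\phi\ge-a$ on $(\tau,\rho)\times O$. The converse
holds under $(\cA2)$ with $K\in\cL^2$.
\end{lem}

\begin{proof}
Add to $\phi$ the corrector with terminal value $\sup_{\partial_p}(u-\phi)^+$ and
rate $a+\eps$. By \eqref{shift}, it suffices to show that $u\le\phi$ at time $\tau$
when $u\le\phi$ on $\partial_p$ and $\cR_\phi\ge\eps$.

Put $m_t=\max_{\overline O}(u-\phi)^+(t\wedge\rho,\cdot)$, which vanishes for
$t\ge\rho$. By \cite[Theorem~5.2]{EKPPQ}, the reflected equation
\[
-dy=L|Z|\,dt+dk-Z\,dW,\qquad y_T=0,\qquad y\ge m,\qquad\int_0^T(y-m)\,dk=0
\]
has a square integrable solution with $k$ continuous and increasing. Let
$\tau'=\inf\{t\ge\tau:y_t=m_t\}$. As $k$ is constant on $[\tau,\tau']$, we have
$m_\tau\le y_\tau=\cE_\tau[m_{\tau'}]$. If $\bP(m_\tau>0)>0$, then
$\Omega'=\{m_{\tau'}>0\}$ has positive probability. On $\Omega'$ we have
$\tau'<\rho$, and the lexicographically first maximizer $\xi$ of
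$(u-\phi)(\tau',\cdot)$ lies in $O$. Shrink $\Omega'$ so that
$\bB_\delta(\xi)\subset O$ for a fixed $\delta$. The corrector
$\eta_t=\cE_t[k_T-k_{\tau'}]$ equals $y_t+k_t-k_{\tau'}\ge m_t$ for $t\ge\tau'$, and
$\eta_{\tau'}=m_{\tau'}$. Hence $\phi+\eta$ is a strict upper contact, which is
impossible.

Conversely, suppose that $u$ has a strict upper contact. Shrink $\Omega'$ so that
$|\xi-x_0|<\delta/4$ there for a deterministic $x_0$, and set $\rho=\tau$ off
$\Omega'$. Take $O=\bB_{\delta/2}(x_0)$ and
\[
\phi_\lambda=\phi+\lambda\big(|x-x_0|^2-\delta^2/4\big)+\tfrac\eps2(t-\tau)^+.
\]
By $(\cA2)$, $\cR_{\phi_\lambda}\ge\eps/2-C\lambda K$ on $(\tau,\rho)\times O$. Apply
\eqref{LC} to $\phi_\lambda$ and divide by $\lambda$. On $\Omega'$ this gives
\[
\frac{3\delta^2}{16}\le\cE_\tau\Big[
1_{\Omega'}\Big(\frac{\delta^2}4-\frac{\eps(\rho-\tau)}{2\lambda}\Big)^+
+\int_\tau^T\Big(CK_s-\frac\eps{2\lambda}\Big)^+ds\Big].
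\]
The right side tends to zero in $L^2$ as $\lambda\downarrow0$, a contradiction.
\end{proof}

In the next statement and in Proposition~\ref{prop-closure}, $(\cdot)^\pm$ denotes
positive and negative parts.

\begin{lem}[Stability]\label{lem-stab}
Let $H$ satisfy $(\cA1)$ and $(\cA2)$ and be localized. Let $H_n$ satisfy
$(\cA1)$\textup{(i)} with the same $L$ and converge to $H$ locally uniformly in
$J$, and suppose that
\begin{equation}\label{dom}
(H_n(t,J))^\pm\le(H(t,J))^\pm+C_R\big(\Lambda_R(t)+|J|\big)
\qquad\text{for }|x|\le R.
\end{equation}
Let $u_n$ be subsolutions for $H_n$ in $\bR^d$, uniformly bounded on bounded sets.
If $u_n\to u$ locally uniformly in probability, then $u$ is a subsolution for $H$.
\end{lem}

\begin{proof}
Let $O\subset\bB_R$ and $\tau,\rho,\phi,a$ be as in Lemma~\ref{lem-LC} for $H$. Put
$a_n=1_{(\tau,\rho]}\sup_O(-\cR^{H_n}_\phi-a)^+$, so that $a_n\to0$ a.e. On the
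cylinder, $H$ evaluated along $\phi$ is at most $a+|\dt\phi|$. Hence \eqref{dom}
bounds $a_n$ by a fixed element of $\cL^2$. Apply \eqref{LC} to $u_n$ with
$a+a_n$ and pass to the limit by \eqref{Ebound}. Thus $u$ satisfies \eqref{LC}.
\end{proof}

The following lemma is used only for existence and for
Proposition~\ref{prop-sharp}. It is proved in the appendix.

\begin{lem}[Consistency]\label{lem-cons}
Let $(\cA1)$\textup{(i)} and $(\cA2)$ hold with bounded $K$. A test field $u$ has no
strict upper contact for which $\cR_u\le0$ on $(\tau,\rho)\times\bB_\delta(\xi)$
a.s.\ on $\Omega'$.
\end{lem}

\subsection{The continuous dependence estimate}

In this subsection $\cO$ is bounded, $M\ge1$ and $M_1=M+2$. Let $\bJ_R$ be the set
of $J$ with $x\in\overline\cO$ and $|r|,|p|,|A|\le R$. The components $z$ and $B$
are unrestricted.

\begin{lem}[Deterministic envelope]\label{lem-env}
Let $H$ satisfy $(\cA1)$\textup{(i)}, let $u$ be a subsolution in $\cO$ with
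$|u|\le M$, and let $\eta$ be a corrector with rate $a$. Suppose that
$H(t,J)-a_t\le\cH(t,\bW_t,J)$ on $\bJ_R$, where $\cH$ is deterministic, continuous
and periodic in $w$. Let $U$ be the infimum of all continuous $g(t,x,w)\ge-M-1$,
periodic in $w$, such that a.s.
\[
u(t,x)-\eta_t\le g(t,x,\bW_t)\qquad\text{on }[0,T]\times\overline\cO.
\]
Then $U\le M$ is upper semicontinuous and $u-\eta\le U(\cdot,\cdot,\bW)$ a.s.
Suppose that $\varphi$ is smooth and that $U-\varphi$ has a local maximum equal to
zero at a point where $0\le t<T$, $x\in\cO$, $U>-M-1$ and
$|\varphi|,|D_x\varphi|,|D_x^2\varphi|<R$. Then the lifted operator of $\cH$, applied
to $\varphi$, is nonpositive at that point.
\end{lem}

\begin{proof}
The admissible functions $g$ include the constant $M$ and are stable under minima.
By Lindel\"of's theorem, $U$ is the decreasing limit of admissible functions
$g_j$. This proves the first assertions.

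Regard $w$ as a point of the torus. We may assume that the maximum, at
$(t_0,x_0,w_0)$, is strict. Suppose that the lifted operator is positive there.
Choose a small neighborhood $Q=I\times O\times O'$ of this point, relatively open
in $[0,T)\times\cO\times$ torus, and $\delta>0$ with the following properties. On
$\overline Q$, the function $\varphi-\delta$ exceeds $-M-1$, has its jet in $\bJ_R$
and has a positive lifted operator. On the relative boundary of $Q$ we have
$U<\varphi-\delta$. Extend $\varphi$ smoothly from $\overline Q$ and put
$\phi=\varphi(t,x,\bW_t)-\delta+\eta$.

Fix $t\in I$, and let $\rho$ be the first $s\ge t$ with
$(s,\bW_s)\notin I\times O'$. By \eqref{shift} and \eqref{lift}, $\cR_\phi\ge0$ on
$(t,\rho)\times O$. On the event $\{\bW_t\in O'\}$ we have $u\le\phi$ on
$\partial_p$, so \eqref{LC} gives $u(t,\cdot)\le\phi(t,\cdot)$ on $O$. By
continuity, a.s., $u-\eta\le\varphi-\delta$ whenever $(t,x,\bW_t)\in Q$.

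By compactness, $g_j<\varphi-\delta$ on the relative boundary of $Q$ for some $j$.
The function equal to $g_j\wedge(\varphi-\delta)$ in $Q$ and to $g_j$ elsewhere is
therefore admissible. This contradicts $U=\varphi$ at $(t_0,x_0,w_0)$.
\end{proof}

For the rest of this subsection, $H$ satisfies $(\cA1)$ and one of $(\cA2)$,
$(\cA2')$, and is localized. For all $R,\delta>0$ there is then $k\in\cL^2$ with
\begin{equation}\label{subquad}
|H(t,J)-H(t,x,r,0,0,z,0)|\le k_t+\delta|B|^2,\qquad
|H(t,J)|\le k_t+\delta S(J)\qquad\text{on }\bJ_R.
\end{equation}
Under $(\cA2)$ this is Young's inequality. Under $(\cA2')$, observe that the matrix
with blocks $A,B,0$ lies between $\diag(A\mp\lambda I,\mp BB'/\lambda)$. Use the
monotonicity of $\bF$ with $\lambda=1/(2\delta)$, and then $(\cA2')$ along a segment
from $(p,A\pm\lambda I)$ to $0$. The second bound follows from the first and
$(\cA1)$.

The next lemma says that a small change of unknown makes \eqref{structure}
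coercive in the unbounded variables. Fix $R_0\ge M$ with $\cO\subset\bB_{R_0}$, and
put $\mu=\mu_{R_0}$.

\begin{lem}\label{lem-frozen}
Let $0<\eps<1/2$ and let $\mathcal I\subset[M_1,\infty)$ be finite. There are
$c>0$, numbers $\kappa_\alpha\in(0,\eps/\alpha]$ for $\alpha\in\mathcal I$, and
$0\le\ell\in\cL^2$ with
$\|\ell\|_{\cL^2}\le\|\mu(\cdot,2\eps)\|_{\cL^2}+C\eps$, where $C$ is independent
of $\eps$ and $\mathcal I$, such that
\begin{equation}\label{frozen}
\gamma^{-1}\bF(t,x,r,\gamma q,\gamma X-\kappa qq')-\bF(t,y,r,q,Y)
\le\ell_t-c\big(|z|^2+|X_{21}|^2+|Y_{21}|^2\big).
\end{equation}
Here $\alpha\in\mathcal I$, $\kappa=\kappa_\alpha$, $|\gamma-1|\le M_1\kappa$,
$x,y\in\overline\cO$, $\alpha|x-y|^2\le\eps^2$, $|r|\le M$, $q=(\alpha(x-y),z)$ and
$(X,Y)\in\cM_\alpha$.
\end{lem}

\begin{proof}
Put $b^2=|X_{21}|^2+|Y_{21}|^2$ and $p=\alpha(x-y)$. Then $|p|^2\le\alpha$ and
$\frac12\le\gamma\le\frac32$. In the definition of $\cM_\alpha$, take $\bar a=0$ and
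$a=X_{21}'\zeta/(6\alpha)$, and sum over $\zeta=e_k$. This gives
$|X_{21}|^2\le6\alpha\tr(Y_{22}-X_{22})$. Taking $a=0$ gives the same bound for
$Y_{21}$, so
\begin{equation}\label{trace}
\tfrac12\tr(X_{22}-Y_{22})\le-\frac{b^2}{24\alpha}.
\end{equation}
The left side of \eqref{frozen} is at most $\Delta_0+\Delta_1-\frac\kappa3|z|^2$,
where
\[
\Delta_0=\bF(t,x,r,q,X)-\bF(t,y,r,q,Y),\qquad
\Delta_1=\gamma^{-1}H(t,\tilde J)-H(t,J),
\]
$J=(x,r,p,X_{11},z,X_{21})$ and
$\tilde J=(x,r,\gamma p,\gamma X_{11}-\kappa pp',\gamma z,\gamma X_{21}-\kappa zp')$.

\textbf{Case $(\cA2)$.} Take $\kappa=\eps/\alpha$ and $\Lambda=\Lambda_{R_0}+K$. Put
$\Pi=\Lambda\alpha+(\Lambda\alpha)^{1/2}|z|+\Lambda^{1/2}b$. The Lipschitz bounds and
\eqref{trace} give $|\Delta_1|\le C\kappa\Pi$ and $\Delta_0\le C\Pi-b^2/(24\alpha)$.
Since $|x-y|\le\kappa\alpha^{1/2}$, inequality \eqref{structure} gives
$\Delta_0\le\mu(t,2\eps)+\kappa\Pi$. Average the two bounds on $\Delta_0$ with weights
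$\kappa$ and $1-\kappa$. The left side of \eqref{frozen} is then at most
\[
\mu(t,2\eps)+\kappa\Big(C\Pi-\frac{|z|^2}3-\frac{b^2}{24\alpha}\Big)
\le\mu(t,2\eps)+C'\eps\Lambda_t-\frac\kappa6|z|^2-\frac\kappa{48\alpha}b^2.
\]

\textbf{Case $(\cA2')$.} Let $\bar\alpha=\max\mathcal I$; we use one
$\kappa\le\eps/\bar\alpha$ for all $\alpha$. We have $\Delta_0\le\mu(t,2\eps)$. By
$(\cA2')$, \eqref{subquad} and \eqref{trace}, also
$\Delta_0\le k_t-b^2/(48\bar\alpha)$ for some $0\le k\in\cL^2$. Averaging with a weight
$\delta\in(0,1)$ such that $\delta\|k\|_{\cL^2}\le\eps$, we get
$\Delta_0\le\mu(t,2\eps)+\delta k_t-2c_1b^2$ with $c_1>0$.

Put $\Pi=c_1b^2+\frac\kappa6|z|^2$. Since $\kappa|p|^2\le1$, the first bound in
\eqref{subquad} and the Lipschitz bound in $z$ give $\Delta_1\le k'_t+\Pi/2$, where
$0\le k'\in\cL^2$ does not depend on $\kappa$. Let $\ell^\kappa_t$ be the supremum of
$(\Delta_1-\Pi)^+$ over all admissible arguments. Then $\ell^\kappa\le k'$, and only
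arguments with $\Pi\le2k'_t$ contribute. For these, $b$ is bounded and
$\kappa|z|\to0$ uniformly as $\kappa\downarrow0$. Hence $\tilde J-J\to0$ and
$\kappa H(t,\tilde J)\to0$ uniformly, and $(\cA2')$ gives $\ell^\kappa_t\to0$. Choose
$\kappa$ with $\|\ell^\kappa\|_{\cL^2}\le\eps$ and put
$\ell=\mu(\cdot,2\eps)+\delta k+\ell^\kappa$. The left side of \eqref{frozen} is at
most $\ell_t-\Pi$.
\end{proof}

Let $\partial_\eps$ be the set of $(t,x,y)\in[0,T]\times\overline\cO\times\overline\cO$
such that $|x-y|\le\eps$ and at least one of $t=T$, $x\in\partial\cO$,
$y\in\partial\cO$ holds.

\begin{thm}[Continuous dependence]\label{thm-key}
For each $\eps\in(0,1/2)$ there are $R<\infty$ and $0\le\ell^\eps\in\cL^2$, depending
only on $H,\cO,M,\eps$, with $\|\ell^\eps\|_{\cL^2}\to0$ as $\eps\downarrow0$ and with
the following property. Let $H_1,H_2$ satisfy $(\cA1)$\textup{(i)} with the same $L$,
and let $|H_i-H|\le e_t+S/R$ on $\bJ_R$ for some $0\le e\in\cL^2$. If $u$ is a
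subsolution for $H_1$ and $v$ is a supersolution for $H_2$ in $\cO$, both bounded by
$M$, then a.s.\ on $[0,T]\times\overline\cO$,
\begin{equation}\label{key}
u-v\le\eps+2\,\cE_t\Big[\Gamma_\eps+\int_t^T(\ell^\eps_s+e_s+\eps)\,ds\Big],\qquad
\Gamma_\eps:=\sup_{\partial_\eps}\big(u(s,x)-v(s,y)\big)^+.
\end{equation}
\end{thm}

\begin{proof}
Let $\alpha_0=8M_1^2/\eps$ and
$\mathcal I=\{2^j\alpha_0:1\le j\le\lceil32M/\eps^2\rceil\}$. Take $c$,
$\kappa_\alpha$ and $\ell=\ell^\eps$ from Lemma~\ref{lem-frozen}, and put
$R=M_1+6\max\mathcal I+25/c$.

\textbf{Step 1. Approximation of the Hamiltonian.}
By \eqref{subquad}, $(H(t,\cdot)/(1+S),\ell_t)$ is a predictable process with values
in the separable space $C_0(\bJ_R)\times\bR$. Partition the set of full measure on
which $(\cA1)$, \eqref{subquad} and \eqref{frozen} hold into predictable sets
$E_1,E_2,\dots$ on which this process oscillates by less than $\delta\le1/(2R)$. Let
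$(H^{(i)},\ell^{(i)})$ be the value of $(H,\ell)$ at a point of $E_i$. Merge the sets
with $i>n$, and the null set, into $E_1$. Apply Lemma~\ref{lem-approx}(ii) and put
\[
\cH(t,w,J)=\sum_{i\le n}\pi_i(t,w)H^{(i)}(J),\qquad
\hat\ell(t,w)=\sum_{i\le n}\pi_i(t,w)\ell^{(i)}.
\]
By \eqref{subquad} with $1/(4R)$ in place of $\delta$,
\begin{equation}\label{markov}
|H-\cH(t,\bW_t,\cdot)|\le e'_t+S/R\quad\text{on }\bJ_R,\qquad
|\ell_t-\hat\ell(t,\bW_t)|\le e'_t,
\end{equation}
where
$e'=\delta+(k+\ell+C_\delta)1_{\cup_{i>n}E_i}+C_{\delta,n}\sum_{i\le n}|\pi_i-1_{E_i}|$.
Choosing $\delta$, then $n$, then the $\pi_i$, we make $\|e'\|_{\cL^2}$ as small as we
wish. Inequality \eqref{frozen} is preserved by convex combinations. It therefore
holds for $(\cF(t,w,\cdot),\hat\ell(t,w))$ at every $(t,w)$, with the same $c$.

\textbf{Step 2. The envelopes.}
Take $g$ from Lemma~\ref{lem-approx}(i) for $u$, with the same $\bW$ as above. Let
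$\mathcal N$ be a relatively open neighborhood of $\partial_\eps$. Let $\eta$ be the
corrector with rate $a=\ell+e+2e'+\eps$ and terminal value
\[
\sup_{\mathcal N}\big(u(t,x)-v(t,y)\big)^++\sup_{t,x}|u(t,x)-g(t,x,\bW_t)|.
\]
On $\bJ_R$, inequality \eqref{markov} gives
\[
H_1-a\le\cH+2S/R,\qquad H_2+a\ge\cH-2S/R+\hat\ell+\eps.
\]
Let $U\in[-M-1,M]$ be the upper envelope of $u-\eta$ from Lemma~\ref{lem-env}, and
let $V\in[-M,M+1]$ be the analogous lower envelope of $v+\eta$. We claim that
\begin{equation}\label{bdry}
U(t,x,w)\le V(t,y,w)\qquad\text{for }(t,x,y)\in\partial_\eps\text{ and all }w.
\end{equation}
By the choice of $\eta$, we have $u-\eta\le g(\cdot,\cdot,\bW)$, so $U\le g$. Also
$g(t,x,\bW_t)\le v(t,y)+\eta_t$ on $\mathcal N$. Given $(t_0,x_0,y_0)\in\partial_\eps$,
take a continuous $\chi(t,y)\in[0,1]$ that equals one at $(t_0,y_0)$ and vanishes
unless $(t,x_0,y)\in\mathcal N$. Then $\chi g(t,x_0,w)-(1-\chi)M$ is admissible in the
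definition of $V$. Hence $V(t_0,y_0,w)\ge g(t_0,x_0,w)$, which proves \eqref{bdry}.

We shall show that $U\le V+\eps$. This gives $u-v\le\eps+2\eta$, and \eqref{key}
follows when $\mathcal N$ shrinks to $\partial_\eps$ and the errors $e'$ and $u-g$
tend to zero.

\textbf{Step 3. Doubling of variables.}
Suppose that $\max(U-V)>\eps$. The function
\[
m(\alpha)=\max\Big\{U(t,x,w)-V(t,y,w)-\frac\alpha2|x-y|^2\Big\}
\]
is nonincreasing with values in $(\eps,2M]$. So
$m(\alpha/2)-m(\alpha)\le\eps^2/16$ for some $\alpha\in\mathcal I$. Fix this $\alpha$,
put $\kappa=\kappa_\alpha$, and define $\hat U$ by
\[
U=\Theta(\hat U),\qquad\Theta(r)=r+\tfrac\kappa2(M_1^2-r^2).
\]
The map $\Theta$ is an increasing diffeomorphism of $[-M_1,M_1]$, and
$0\le U-\hat U\le\eps^2/16$. For each $n$, take a maximum point of
\[
\hat U(t,x,w)-V(s,y,\bar w)-\frac\alpha2|x-y|^2
-\frac n2\big(|t-s|^2+|w-\bar w|^2\big),
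\]
with $w\in[0,2\pi]^N$; it exists by periodicity. We omit the index $n$. By
\cite[Proposition~3.7]{CIL}, $n(|t-s|^2+|w-\bar w|^2)\to0$, and a subsequence of
these points converges to a maximizer subject to $t=s$ and $w=\bar w$. The value
$\hat m$ at this limit satisfies
\[
0<m(\alpha)-\frac{\eps^2}{16}\le\hat m\le m(\alpha/2)-\frac\alpha4|x-y|^2.
\]
Thus $\alpha|x-y|^2\le\eps^2/2$ at the limit, and by \eqref{bdry} the limit is not in
$\partial_\eps$. For large $n$ along the subsequence we therefore have $t,s<T$,
$x,y\in\cO$, $\alpha|x-y|^2\le\eps^2$ and $-M\le V<U\le M$.

\textbf{Step 4. The contradiction.}
Apply \eqref{sums} to $\hat U$ and $V$ with $\mathsf A=\diag(n,\alpha I_d,nI_N)$. Define
$X,\tilde Y\in\bS^{d+m}$ by
\[
X[a,\zeta]=\mathbf X[0,a,h(t)\zeta],\qquad
\tilde Y[a,\zeta]=\mathbf Y[0,a,h(s)\zeta].
\]
Let $Y$ be $\tilde Y$ with $3n|h(t)-h(s)|^2I_m$ added to the block $\tilde Y_{22}$. Then
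$(X,Y)\in\cM_\alpha$. Put
\[
q=(p,z)=\big(\alpha(x-y),\,nh(t)'(w-\bar w)\big),\qquad
\tilde q=\big(p,\,nh(s)'(w-\bar w)\big).
\]
As $h$ is Lipschitz, $Y-\tilde Y\to0$ and $q-\tilde q\to0$.

Let $\gamma=\Theta'(\hat U)=1-\kappa\hat U$ and $\Xi=|z|^2+|X_{21}|^2+|Y_{21}|^2$. By the
chain rule, the corresponding jet of $U$ has time derivative $\gamma n(t-s)$, and it
enters \eqref{lift} through $\gamma q$ and $\gamma X-\kappa qq'$. For this jet and for
the jet of $V$, the components $(r,p,A)$ have norm less than $R$. Since
$\kappa|p|\le1$, the values of $S$ at the two jets are at most $5\Xi$ and $2\Xi+o(1)$.
The inequalities of Lemma~\ref{lem-env} pass to closed jets by continuity, and give
\begin{align*}
-n(t-s)&\le\gamma^{-1}\cF(t,w,x,U,\gamma q,\gamma X-\kappa qq')+20\,\Xi/R,\\
-n(t-s)&\ge\cF(s,\bar w,y,V,\tilde q,\tilde Y)+\hat\ell(s,\bar w)+\eps-4\,\Xi/R-o(1).
\end{align*}
In the first line we may replace $U$ by $V$, by monotonicity in $r$. In the second,
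replacing $(s,\bar w,\tilde q,\tilde Y)$ by $(t,w,q,Y)$ costs $o(1)(1+\Xi)$, because
the $\pi_i$ are uniformly continuous. Subtracting and using \eqref{frozen}, we obtain
\[
\eps\le-\Big(c-\frac{24}R\Big)\Xi+o(1)(1+\Xi)\le-\frac c{25}\,\Xi+o(1)(1+\Xi).
\]
This is false for large $n$.
\end{proof}

\section{Existence of the viscosity solution}

We begin with Markovian data. Even there an argument is needed, because
Definition~\ref{def-visc} admits many more test functions than the deterministic
definition.

\begin{lem}\label{lem-markov}
Let $\cH(t,w,J)$ be deterministic and continuous, with $\cH^0$ bounded. Suppose that
$\cH(\cdot,w,\cdot)$ satisfies $(\cA1)$\textup{(i)} and $(\cA2)$ with constants $L,K$
independent of $(t,w)$. Suppose also that its lifted operator satisfies
\eqref{CILcond} in $y=(x,w)$, on bounded sets of $(y,r)$. For bounded continuous
$g(x,w)$, the lifted equation with $U(T,\cdot)=g$ has a unique bounded continuous
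viscosity solution $U$. Moreover, $U(t,x,\bW_t)$ is a viscosity solution of
\eqref{BSPDE} with $H=\cH(t,\bW_t,\cdot)$ and $G=g(\cdot,\bW_T)$.
\end{lem}

\begin{proof}
Extend $\cH$ and $h$ to $-1<t<0$ by their values at $0$. For large $C$, subtracting
$\eps e^{-Ct}(\varpi(x)+\varpi(w))$ preserves subsolutions of the lifted equation, and
adding it preserves supersolutions. So \cite[Theorem~8.2]{CIL}, applied on large
balls with $r$ truncated, gives comparison for bounded semicontinuous sub- and
supersolutions. This proves uniqueness.

Let $\mathscr S$ be the set of bounded continuous functions on
$(-1,T]\times\bR^{d+N}$ that are at most $g$ at time $T$ and that, near each point with
$t<T$, are maxima of finitely many smooth subsolutions. It is stable under maxima.
Hence $\underline U=\sup\mathscr S$ is the increasing limit of a sequence
$U_j\in\mathscr S$, and it is lower semicontinuous. Given $y_0$ and $\eps>0$, the set
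$\mathscr S$ contains
\[
g(y_0)-\eps-C\chi(y-y_0)-C'(T-t).
\]
Here $\chi\ge0$ is smooth, vanishes at $0$ and equals one outside a small ball, and
$C$ and then $C'$ are large. Thus $\underline U(T,\cdot)=g$. Define $\overline U$
symmetrically. Comparison gives $\underline U\le\overline U$, so both are bounded.

The function $\underline U$ is a supersolution. Otherwise a smooth strict subsolution
$\varphi$ touches it strictly from below at the center of a small ball $Q$. For small
$\delta>0$ and large $j$, the function $\varphi+\delta$ is a subsolution in $Q$ and is
less than $U_j$ on $\partial Q$. Replacing $U_j$ by $U_j\vee(\varphi+\delta)$ in $Q$
gives a member of $\mathscr S$ that exceeds $\underline U$ at the center, which is
absurd. Likewise $\overline U$ is a subsolution. By comparison,
$U=\underline U=\overline U$ is a continuous solution. By Dini's theorem, $U_j\to U$
locally uniformly.

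Suppose that $U_j(t,x,\bW_t)$ has a strict upper contact. Cover $\{t<T\}$ by countably
many relatively compact open sets near whose closures $U_j$ is a finite maximum of
smooth subsolutions. After shrinking $\Omega'$, $\delta$ and $\rho$, the point
$(t,x,\bW_t)$ stays in one of these sets throughout the contact cylinder, and one
fixed function $\varphi$ attains the maximum at $(\tau,\xi,\bW_\tau)$. After a cutoff,
the contact is then one for the test field $\varphi(t,x,\bW_t)$. This contradicts
Lemma~\ref{lem-cons}. So $U_j(t,x,\bW_t)$ is a subsolution, and so is $U(t,x,\bW_t)$ by
Lemma~\ref{lem-stab}. The supersolution property follows in the same way from
$\overline U$.
\end{proof}

\begin{prop}\label{prop-closure}
Let $(H,G)$ satisfy $(\cA1)$, $(\cA2)$ and $(\cA3)$, and let $H_n$ satisfy
$(\cA1)$\textup{(i)} and $(\cA2)$ with the same $L$ and $K$. Suppose that $H_n\to H$ and
$G_n\to G$ locally uniformly a.e., that \eqref{dom} holds, and that
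$|G_n|\le|G|+C$ and $|H_n^0|\le|H^0|+C$. If each $(H_n,G_n)$ has a bounded viscosity
solution $u_n$, then $u_n$ converges locally uniformly in probability to a viscosity
solution $u\in\cU$ of \eqref{BSPDE}. If $G$ and $H^0$ are bounded, so is $u$.
\end{prop}

\begin{proof}
\textbf{Step 1. A uniform bound.}
Let $P=P_\nu$ be as in $(\cA3)$, and localize along $(\rho_k)$. Apply \eqref{LC} to
$u_n$ on $\bB_R$ up to $\rho_k$, with $\phi=\eps(1+T-t)P$, and use \eqref{barrier} and
\eqref{Ebound}. Let $k\to\infty$ and then $R\to\infty$. The lateral boundary term
disappears because $u_n$ is bounded. Together with the symmetric lower bound, this
gives
\begin{equation}\label{apriori}
|u_n(t,x)|\le\eps(1+T)P(t,x)+C_\lambda\big(E_t(\zeta_\eps+C')^\lambda\big)^{1/\lambda}.
\end{equation}
Take $\lambda$ close to one and use Doob's inequality. For each $\delta>0$ we obtain a
continuous adapted process $N^\delta$, independent of $n$, with
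$|u_n|\le\delta P+N^\delta$ and $\bar N^\delta=\sup_tN_t^\delta\in L^{1+}$. For bounded
data, $\zeta_\eps$ is bounded uniformly in $\eps$, so the $u_n$ are uniformly bounded.

\textbf{Step 2. Convergence.}
Choose $(\rho_k)$ so that $N^1$ is also bounded up to $\rho_k$. Fix $\delta$, a radius
$R_1>1$ and $k$. Apply Theorem~\ref{thm-key} in $\bB_{R_1}$ to $u_n-2\delta P$ and
$u_j+2\delta P$, stopped at $\rho_k$, with $e=e_n+e_j$ and
\[
e_n=1_{[0,\rho_k]}\sup_{\bJ_R}\big(|H_n-H|-S/R\big)^+.
\]
The quantities $M$, $R$ and $\ell^\eps$ do not depend on $n$ and $j$. On $\bJ_R$ we have
$|H_n-H|\le C(\Lambda_{R_1}+K+|z|+K^{1/2}|B|)$. Hence $e_n\le C(\Lambda_{R_1}+K)$, and
for fixed $(\omega,t)$ the supremum may be restricted to a compact set independent of
$n$. Thus $e_n\to0$ in $\cL^2$. The boundary term satisfies
\[
\Gamma_\eps\le2\bar N^\delta1_{\{\rho_k<T\}}
+\Big(2\bar N^\delta-\delta\inf_{t,\,|x|\ge R_1-1}P\Big)^+
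+(2\bar N^\delta)\wedge
\sup_{\substack{|x|,|y|\le R_1\\|x-y|\le\eps}}|G_n(x)-G_j(y)|.
\]
Let $n,j\to\infty$, $\eps\to0$, $k\to\infty$ and $R_1\to\infty$, in this order. By
dominated convergence and \eqref{Ebound}, the right side of \eqref{key} tends to zero
uniformly in $t$, in probability. As $\delta$ is arbitrary, $(u_n)$ is Cauchy for
locally uniform convergence in probability. Its limit is a field, which lies in $\cU$
by Step~1. It is a solution by Lemmas~\ref{lem-stop} and~\ref{lem-stab}.
\end{proof}

\begin{thm}[Existence]\label{thm-exist}
Under $(\cA1)$, $(\cA2)$ and $(\cA3)$, equation \eqref{BSPDE} has a viscosity solution
$u\in\cU$. It is bounded if $G$ and $H^0$ are bounded.
\end{thm}

\begin{proof}
In Steps 1--3, $K$ is a constant and $G$, $H^0$ are bounded. Condition \eqref{dom} is
then automatic for approximations with the same bounds.

\textbf{Step 1.} Let $H$ be independent of $(\omega,t)$. If $\mathbf X,\mathbf Y$ satisfy
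\eqref{sums} in $y=(x,w)$ with $\mathsf A=\alpha I$, then
$(\Sigma_t'\mathbf X\Sigma_t,\Sigma_t'\mathbf Y\Sigma_t)\in\cM_\alpha$. For
$z=\alpha h(t)'(w-\bar w)$ we have $|x-\bar x||z|\le C\alpha|y-\bar y|^2$. So
\eqref{structure} implies \eqref{CILcond} for every $h$. Approximate $G$ by
$\sum_i\pi_i(T,\bW_T)G^{(i)}(x)$, and apply Lemma~\ref{lem-markov} and
Proposition~\ref{prop-closure}.

\textbf{Step 2.} Let $0=t_0<\dots<t_n=T$. Suppose that on each $(t_i,t_{i+1}]$ the
Hamiltonian is an $\sF_{t_i}$-measurable choice among finitely many Hamiltonians as
in Step~1. Proceed backward in $i$: solve with terminal value $u(t_{i+1},\cdot)$ for
each of these Hamiltonians, and select the solution on $[t_i,t_{i+1}]$ accordingly.
A strict contact for the resulting field would restrict to one for a single piece.
So this field is a bounded solution.

\textbf{Step 3.} For general $H$ with bounded data, regard $H(t,\cdot)$ as a predictable
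process in the separable space of continuous functions of $J$. Almost all its values
satisfy the hypotheses of Step~1. Approximate it in measure by processes taking
finitely many such values. Then approximate their level sets by finite unions of
predictable rectangles. This yields Hamiltonians as in Step~2 that converge a.e.\
along a subsequence, and Proposition~\ref{prop-closure} applies.

\textbf{Step 4.} In general, let $T_n$ denote truncation at $\pm n$, and put
\[
G_n=T_nG,\qquad H_n=1_{\{K\le n\}}\big(H-H^0+T_nH^0\big).
\]
Then $H_n$ satisfies $(\cA1)$, with the modulus of continuity of $H^0(t,\cdot)$ on
$\overline\bB_R$ added to $\mu_R$. Step~3 gives bounded solutions $u_n$. Since
$(H_n)^\pm\le(H)^\pm+|H^0|$, Proposition~\ref{prop-closure} completes the proof.
\end{proof}

\section{Uniqueness of the viscosity solution}

\begin{thm}[Comparison on bounded domains]\label{thm-local}
Assume $(\cA1)$ and one of $(\cA2)$, $(\cA2')$. Let $\cO$ be bounded and open. Let $u$ be
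a subsolution and $v$ a supersolution in $\cO$, with
$\sup_{[0,T]\times\overline\cO}(u-v)^+\in L^\lambda$ for some $\lambda>1$. Let $\Gamma$ be
the supremum of $(u-v)^+$ over
$([0,T]\times\partial\cO)\cup(\{T\}\times\overline\cO)$. Then a.s.
\[
u(t,x)-v(t,x)\le C\big(E_t\Gamma^\lambda\big)^{1/\lambda}
\qquad\text{on }[0,T]\times\overline\cO,
\]
where $C$ depends only on $\lambda,L,T$. In particular, $u\le v$ if $\Gamma=0$.
\end{thm}

\begin{proof}
Localize along $(\rho_k)$ and apply Theorem~\ref{thm-key} with $e=0$. As
$\eps\downarrow0$, the variable $\Gamma_\eps$ converges boundedly to the boundary
supremum $\Gamma^k$ of the stopped difference. By \eqref{Ebound},
$(u-v)(t\wedge\rho_k,x)\le C(E_t(\Gamma^k)^\lambda)^{1/\lambda}$. Almost surely
$\Gamma^k=\Gamma$ for large $k$, and $\Gamma^k\le\sup(u-v)^+$. Dominated convergence and
continuity finish the proof.
\end{proof}

\begin{thm}[Comparison and uniqueness]\label{thm-unique}
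Assume $(\cA1)$ and $(\cA2)$. Let $u$ be a subsolution and $v$ a supersolution in
$\bR^d$, with $u^+,v^-\in\cU$ and $u(T,\cdot)\le v(T,\cdot)$. Then a.s.\ $u\le v$ on
$[0,T]\times\bR^d$. If $(\cA3)$ also holds, \eqref{BSPDE} has exactly one viscosity
solution in $\cU$.
\end{thm}

\begin{proof}
Let $\nu$ and $\nu'$ be exponents for $u^+$ and $v^-$. By \eqref{barrier},
$u-2\eps P_\nu$ is a subsolution and $v+2\eps P_{\nu'}$ is a supersolution. Their
difference is at most $\zeta-\eps P_\nu$ for some $\zeta\in L^{1+}$. Apply
Theorem~\ref{thm-local} in $\bB_R$. The boundary term is bounded by $\zeta$ and a.s.\
vanishes for large $R$. Let $R\to\infty$ and then $\eps\to0$. The last assertion follows
with Theorem~\ref{thm-exist}.
\end{proof}

The class $\cS^2_{\mathrm{pol}}$ of \cite{Qiu26} consists of the fields with
$|u|\le\zeta\varpi^j$ for some $j>0$ and $\zeta\in L^2$.

\begin{cor}\label{cor-pol}
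Assume $(\cA1)$, $(\cA2)$ and $E\exp(\lambda\int_0^TK_t\,dt)<\infty$ for all $\lambda$.
Then $\cS^2_{\mathrm{pol}}\subset\cU$. If also $G$ is $\sF_T$-measurable and continuous
and $|G|+|H^0|\le C\varpi^j$ for some $j>0$, then \eqref{BSPDE} has exactly one
viscosity solution in $\cS^2_{\mathrm{pol}}$.
\end{cor}

\begin{proof}
For $y\ge0$ and $a>0$ we have $\zeta y-ay^3\le\zeta^{3/2}a^{-1/2}$. Hence
\[
\zeta\varpi^j-\eps P_{3j}\le\eps^{-1/2}\zeta^{3/2}\exp\Big(C_j\int_0^TK_t\,dt\Big).
\]
For $\zeta\in L^2$, the right side has all moments of order less than $4/3$. This proves
the inclusion. For constant $\zeta$ it has all moments. So $(\cA3)$ holds with $\nu=3j$,
and \eqref{apriori} places the solution in $\cS^2_{\mathrm{pol}}$.
\end{proof}

By Remark~\ref{rmk-isaacs}, this contains the uniqueness theorem of \cite{Qiu26}, where
$K$ is constant. The moment condition cannot be weakened to any fixed order.

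\begin{prop}\label{prop-sharp}
Let $d=m=1$ and let $j\ge1$ be an integer. There is a pathwise bounded predictable
$K\ge0$, with $E\exp(\lambda\int_0^TK_t\,dt)<\infty$ for all $\lambda<j$, such that
\eqref{BSPDE} with $H=K_txp$ and $G=0$ has a nonzero viscosity solution with
$|u|\le2|x|^j$.
\end{prop}

\begin{proof}
Put $t_n=T(1-2^{-n})$ and $E_n=\{W_{t_i}>W_{t_{i-1}}\text{ for }1\le i\le n\}$, with
$E_0=\Omega$. On $(t_n,t_{n+1}]$ define
\[
N_t=2^{n+1}E_t1_{E_{n+1}},\qquad K_t=\frac{\log2}{j\,(t_{n+1}-t_n)}\,1_{E_n},
\]
and set $N_0=1$, $N_T=0$. Let $n^*$ be the first $n$ for which $E_n$ fails. Then
$\bP(n^*=n)=2^{-n}$, both $N$ and $K$ vanish after $t_{n^*}$, and
$\int_0^TK_t\,dt=n^*j^{-1}\log2$. This gives the moment bound.

The continuous process $y_t=N_t\exp(-j\int_0^tK_s\,ds)$ takes values in $[0,2]$, with
$y_0=1$ and $y_T=0$. Put $u=y_tx^j$. On each $[0,t_n]$, the process $K$ is bounded and
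$u$ is a test field with zero residual. By Lemma~\ref{lem-cons}, $u$ is a viscosity
solution.
\end{proof}

This Hamiltonian satisfies $(\cA1)$ and $(\cA2)$, and zero is a second solution.

\section{Stochastic differential games with random coefficients}

Let the controls $\theta^1,\theta^2$ be progressively measurable with values in compact
metric spaces. Let $\beta,\sigma,f$ be predictable, and continuous in the other
variables. Assume that $f$ and the $\sF_T$-measurable payoff $G$ are bounded and
Lipschitz in $(x,r,z)$ with deterministic constants. Assume that, for a pathwise square
integrable $K$, the Lipschitz constant of $\beta$ in $x$, the square of that of $\sigma$,
$|\beta(t,0,\theta)|$ and $|\sigma(t,0,\theta)|^2$ are at most $K_t$. The payoff is
$\mathcal J(t,x;\theta)=y_t$, where
\begin{align*}
d\mathsf x_s&=\beta(s,\mathsf x_s,\theta_s)\,ds+\sigma(s,\mathsf x_s,\theta_s)\,dW_s,
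&\mathsf x_t&=x,\\
-dy_s&=f(s,\mathsf x_s,y_s,Z_s,\theta_s)\,ds-Z_s\,dW_s,&y_T&=G(\mathsf x_T).
\end{align*}
With nonanticipative strategies $\mathsf s^1,\mathsf s^2$ as in \cite{BL08,QZ23}, the lower
and upper values are
\[
V^-(t,x)=\essinf_{\mathsf s^2}\esssup_{\theta^1}
\mathcal J\big(t,x;\theta^1,\mathsf s^2(\theta^1)\big),\qquad
V^+(t,x)=\esssup_{\mathsf s^1}\essinf_{\theta^2}
\mathcal J\big(t,x;\mathsf s^1(\theta^2),\theta^2\big).
\]
By Remark~\ref{rmk-isaacs}, the Hamiltonians $H^\pm$ of \eqref{Isaacs} satisfy $(\cA1)$,
$(\cA2)$ and $(\cA3)$, with $C(1+K)$ in place of $K$.

\begin{thm}\label{thm-game}
The values $V^\pm$ have continuous versions, which are the unique viscosity solutions in
$\cU$ for $(H^\pm,G)$. In particular, $V^-=V^+$ if $H^-=H^+$.
\end{thm}

\begin{proof}
\textbf{Step 1. Markovian data.}
Suppose that the data are bounded continuous functions of $(t,\bW_t,x,r,z,\theta)$,
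Lipschitz in $(w,x,r,z)$. The game is then Markovian in the state $(\mathsf x,\bW)$.
Buckdahn and Li \cite{BL08} proved that the values of such a game are deterministic
continuous viscosity solutions of its Isaacs equations. These are the lifted equations,
and they satisfy \eqref{CILcond} by the computation in Remark~\ref{rmk-isaacs}.
Substituting $w=\bW_t$ in these values gives $V^\pm(t,x)$. Indeed, substitution is valid
for simple $\sF_t$-measurable $w$ by locality of essential extrema, and the payoff is
Lipschitz in $w$ uniformly in the controls. Lemma~\ref{lem-markov} proves the theorem in
this case.

\textbf{Step 2. Convergence of values.}
Let $(\beta_n,\sigma_n,f_n,G_n)$ satisfy the same bounds as $(\beta,\sigma,f,G)$ and
converge to it locally uniformly a.e. We claim that $V_n^\pm(t,x)\to V^\pm(t,x)$ in
probability. Let $\rho\le T$ be the first time at which $\int_t^\cdot K\,ds$ reaches $k$,
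and let $\rho'\le\rho$ be the first time at which $|\mathsf x|$ reaches $R$. The inequalities
of Gronwall and Burkholder--Davis--Gundy give $E_t1_{\{\rho'<\rho\}}\le C_{k,x}R^{-2}$ and
\[
E_t\sup_{[t,\rho']}|\mathsf x^n-\mathsf x|^2\le C_kE_t\Big[
\Big(\int_t^\rho\|\beta_n-\beta\|\,ds\Big)^2+\int_t^\rho\|\sigma_n-\sigma\|^2ds\Big],
\]
with supremum norms over $|x|\le R$ and all $\theta$. The standard estimate for backward
equations \cite{EPQ97} gives
\[
|\mathcal J_n-\mathcal J|^2\le CE_t\Big[1\wedge\sup_{[t,T]}|\mathsf x^n-\mathsf x|^2
+|G_n-G|^2(\mathsf x_T)+\int_t^T|f_n-f|^2(s,\mathsf x_s,y_s,Z_s,\theta_s)\,ds\Big].
\]
Here $y$ and $E_t\int_t^T|Z|^2ds$ are bounded uniformly in the controls. Split according
to $\{\rho<T\}$, $\{\rho'<\rho\}$ and $\{|Z_s|>R\}$. We find
\[
|\mathcal J_n-\mathcal J|^2\le CE_t1_{\{\rho<T\}}+C_{k,x}R^{-2}+\delta_n,
\]
where $\delta_n\to0$ a.s.\ for fixed $k,R$, and no term on the right depends on the
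controls. Letting $n$, $R$ and $k$ tend to infinity in turn proves the claim.

\textbf{Step 3.}
For bounded $K$, approximate the data by the convex combinations described after
Lemma~\ref{lem-approx}, and compose $\beta_n,\sigma_n$ with the radial projection onto
$\overline\bB_n$. Steps 1 and 2 and Proposition~\ref{prop-closure} identify $V^\pm$ with
viscosity solutions. For general $K$, apply this to $1_{\{K\le n\}}(\beta,\sigma,f)$, whose
Hamiltonians $1_{\{K\le n\}}H^\pm$ satisfy \eqref{dom}. Then use Step~2 and
Proposition~\ref{prop-closure} again. Uniqueness is Theorem~\ref{thm-unique}.
\end{proof}

\begin{rmk}
The motivating example in \cite{Qiu26} is the wealth equation
\[
d\mathsf x=\mathsf x\,(r_t+\theta_t\mu_t)\,dt+\mathsf x\,\theta_t\sqrt{\mathbb V_t}\,dW
\]
with a rough variance process $\mathbb V$. The linear growth condition imposed there
requires $\theta\sqrt{\mathbb V}$ to be bounded. Theorem~\ref{thm-game} covers this
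equation for all continuous adapted $r$, $\mu$ and $\mathbb V\ge0$, when $\theta$ ranges
over a compact set and the utility is bounded and Lipschitz.
\end{rmk}

\appendix
\section{Proof of Lemma~\ref{lem-cons}}

Suppose that such a contact exists. We may assume that $\xi$ is bounded and that the
contact holds on the closed ball. All statements below are made on $\Omega'$ and for times
in $[\tau,\rho]$.

\textbf{Step 1. An interior maximum.}
For $\lambda>0$ and $b\in\bR^d$ with $|b|\le\lambda\delta/16$, put
\[
\phi_b=\phi+\lambda|x-\xi|^2-b\cdot(x-\xi).
\]
Fix $\lambda$ so small that $\cR_{\phi_b}\ge3\eps/4$ on the cylinder and
$K\lambda\delta^2/16\le\eps/4$. Decrease $\rho>\tau$ so that
$(u-\phi)(\cdot,\xi)\ge-\lambda\delta^2/16$. Take $\chi\in C_c^\infty(\bB_\delta)$ with
$0\le\chi\le1$ and $\chi=1$ on $\bB_{\delta/2}$, and set
\[
F=\chi(x-\xi)\big(u-\phi_b+\lambda\delta^2/8\big),\qquad\psi=\dw F,\qquad
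m_t=\max_xF(t,x).
\]
Then $F>0$ at $\xi$ and $F\le0$ outside $\bB_{\delta/2}(\xi)$. So every maximizer lies in
$\bB_{\delta/2}(\xi)$, and $|u-\phi_b|\le\lambda\delta^2/16$ at each of them. Moreover,
\begin{equation}\label{gap}
m_\tau\ge\lambda\delta^2/8,\qquad m_\rho\le\lambda\delta^2/8+|b|\delta.
\end{equation}
For fixed $(\omega,t)$, the function $b\mapsto m_t$ is convex, and the maximizer is unique
wherever this function is differentiable. By Fubini's theorem, for almost every $b$ there
is a unique maximizer $x_t$ for almost every $(\omega,t)$. Fix such a $b$.

\textbf{Step 2. A smooth approximation of the maximum.}
Let $Q$ be a deterministic cube containing $\bB_{2\delta}(\xi)$. Put
\[
m^k_t=\frac1k\log\Big(\frac1{|Q|}\int_Qe^{kF(t,x)}dx\Big),
\]
and let $\langle\cdot\rangle$ denote the mean under the probability on $Q$ proportional to
$e^{kF}dx$. The $m^k$ are uniformly bounded and converge to $m$. For almost every
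$(\omega,t)$, these probabilities converge to the point mass at $x_t$. Let $X^k\le0$ be
$-k$ times the covariance matrix of $(DF,\psi)$. Since $F$ and $\psi$ vanish near
$\partial Q$, integration by parts gives
\[
\langle DF\rangle=0,\qquad X^k_{11}=\langle D^2F\rangle,\qquad
X^k_{21}=\langle D\psi\rangle.
\]
It\^o's formula and the stochastic Fubini theorem give
\[
dm^k=\big(\langle\dt F\rangle-\tfrac12\tr X^k_{22}\big)dt+\langle\psi\rangle\,dW.
\]

\textbf{Step 3. The drift.}
Write $H[u]$ and $H[\phi_b]$ for $H$ evaluated along these fields at $x_t$, where
$Du=D\phi_b$. The residual inequalities give
$\dt F(t,x_t)\ge3\eps/4+H[\phi_b]-H[u]$. Replace $\dt F$, $D^2F$, $\psi$ and $D\psi$ at $x_t$
by their means. The Lipschitz bounds, the monotonicity of $\bF$ and $X^k\le0$ yield
\[
H[u]\le H[\phi_b]-\tfrac12\tr X^k_{22}+L|\langle\psi\rangle|+\eps/4+o(1).
\]
The errors tend to zero a.e.\ as $k\to\infty$. They are bounded by
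$C(\|\dt F\|_C+\|F\|_{C^2}+\|\psi\|_{C^1})$, which belongs to $\cL^2$. Hence the drift of
$m^k$ is at least $\eps/2-L|\langle\psi\rangle|-o_k$, where $o_k\to0$ in $\cL^2$. Girsanov's
theorem gives
\[
m^k_\tau\le\cE_\tau\Big[m^k_\rho-\frac\eps2(\rho-\tau)+\int_\tau^\rho o_k\,dt\Big].
\]
Let $k\to\infty$ and use \eqref{gap}. Then let $b\to0$ through admissible values. We obtain
$\cE_\tau[\tau-\rho]\ge0$ on $\Omega'$. This is impossible, since $\rho>\tau$ there and
$\cE_\tau$ is attained by an equivalent measure. \qed

\end{document}
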